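\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[letterpaper,margin=1in]{geometry}
\parskip\smallskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\L{\mathcal{L}}
\def\O{\mathcal{O}}
\def\W{\mathsf{W}}
\def\e{\varepsilon}
\def\Rd{\R^4_\uparrow}
\newcommand{\Cor}{\mathrm{Cor}}

\begin{document}
\title[Doubly periodic last passage percolation]{Facets of the limit shape and the directed landscape on a torus in doubly periodic Poissonian last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When the Poisson points in a square of side $N$ are repeated periodically over the plane, last passage percolation has a random polygon as its limit shape. This polygon approximates the hyperbola that is the shape of the usual model, and we determine the scales of the approximation. In a compact range of directions, the polygon has of the order of $N^{2/5}$ sides. In a typical direction, its distance from the hyperbola has exact order $N^{-4/5}$, which is polynomially smaller than the Kardar--Parisi--Zhang scale $N^{-2/3}$ of a single period. We construct the directed landscape on every flat torus as a scaling limit of the periodic model. Near a typical direction, the rescaled polygon converges to the shape function of this landscape on a Haar distributed torus, and this function is piecewise linear. The extremes are governed by other exponents: after dilation by $N$, the longest side has order $N^{2/3}(\log N)^{1/3}$ and the greatest distance from the hyperbola has order $N^{1/3}(\log N)^{2/3}$.
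\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Since the work of Kardar, Parisi and Zhang \cite{KPZ86}, planar random growth has been expected to obey two scaling laws. Over a distance $n$, the energy of an optimal path fluctuates by $n^{1/3}$, and the path strays by $n^{2/3}$ from a straight line. For Poissonian last passage percolation, these laws were proved by Baik, Deift and Johansson \cite{BDJ99} and by Johansson \cite{J00}. Hammond and Sarkar \cite{HS20} found the logarithmic corrections that appear when one maximizes over many paths. The full scaling limit of the model is now known to be the directed landscape \cite{DOV22,DV21}.

All of these results describe fluctuation about a limit shape. Few models have an explicit shape, and a standard way to approximate it is to cut a square of side $N$ from the environment and repeat it periodically. The shape of the periodic environment solves a finite optimization problem, and it is a random polygon. How many sides does it have? How far is it from the true shape? What does it look like under magnification?

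We answer these questions for the Poissonian model. One might expect an error of order $N^{-2/3}$, the relative fluctuation of a passage time across one period. In fact a geodesic in a typical direction winds about $N^{1/5}$ times around the torus before it feels the periodicity, and the error has order $N^{-4/5}$. To identify its law, we construct the directed landscape on a torus. Aggarwal, Corwin and Schmid \cite{ACS26} recently constructed the landscape on a cylinder, and they proposed its extension to other space-time manifolds. On a torus, geodesics can close up, and the closed geodesics produce the corners of the polygon.

\subsection{Model definition and main results}
For $u,v\in\R^2$, write $u\prec v$ if each coordinate of $u$ is strictly less than that of $v$. A \emph{chain} is a finite set that is totally ordered by $\prec$, and its \emph{energy} is its cardinality. Given a locally finite set of points and $u\prec v$, a chain \emph{from $u$ to $v$} is a chain of these points that lies in $\{u\}\cup\{z:u\prec z\prec v\}$. We often identify it with the polygonal path from $u$ to $v$ through its points. The last passage time $X(u,v)$ is the greatest energy of such a chain, and a maximizer is a \emph{geodesic}. Note that $X(u,w)\geq X(u,v)+X(v,w)$ when $u\prec v\prec w$.

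Let $\Pi$ be a Poisson process of rate one. For this \emph{planar} model, $k^{-1}X(0,kz)\to 2(z_1z_2)^{1/2}$. The \emph{periodic} model uses the points
\[
\Pi_N=\big(\Pi\cap[0,N)^2\big)+\Lambda,\qquad \Lambda=N\Z^2 .
\]
We write $X_N$ for its passage times, and $g_N(z)=\lim_k k^{-1}X_N(0,kz)$ for $z\succ0$. We parametrize directions by the points $e_\theta=(e^\theta,e^{-\theta})$, at which the planar limit equals two. The error of the periodic approximation in direction $\theta$ is
\[
D_N(\theta)=g_N(e_\theta)-2 .
\]
Throughout, $I$ is a fixed compact interval of directions with positive length. Positive constants $c$ and $C$ may depend on $I$, and $N$ is supposed large.

\subsubsection{Corners and facets}
Lemma \ref{l:polygon} shows that $g_N$ is concave and piecewise linear, so that the limit shape $\{g_N=1\}$ is a polygonal curve. Call $\theta$ a \emph{corner} if $g_N$ is not linear near $e_\theta$. Let $\Cor_N$ be the number of corners in $I$. They divide $I$ into intervals, which we call \emph{facets}. The length of a facet is comparable to that of the corresponding part of the polygon.

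\begin{theorem}\label{t:corners}
We have $cN^{2/5}\leq\E\,\Cor_N\leq CN^{2/5}$. Moreover, for each $\e>0$ there is $C_\e$ such that
\[
\liminf_N\,\P\big(C_\e^{-1}\leq N^{-2/5}\,\Cor_N\leq C_\e\big)\geq1-\e .
\]
\end{theorem}

\subsubsection{Frames, scaled coordinates and the toroidal landscape}
The \emph{frame} of direction $\theta$ is the coordinate system
\begin{equation}\label{e:frame}
x=\tfrac12\big(e^{-\theta}z_1-e^{\theta}z_2\big),\qquad t=\tfrac12\big(e^{-\theta}z_1+e^{\theta}z_2\big).
\end{equation}
We regard $x$ as horizontal and $t$ as time, and write $\Delta x$ and $\Delta t$ for their increments between two points. In this frame, $e_{\theta+\eta}=(\sinh\eta,\cosh\eta)$. The Poisson process has rate two, and the order is given by $|\Delta x|<\Delta t$, so the planar model looks the same in every frame. The lattice $\Lambda$ does depend on the frame, but its covolume is always $V=N^2/2$.

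The \emph{weight} of a chain from $u$ to $v$ is its energy minus $2\Delta t$. Set $W(u,v)=X(u,v)-2\Delta t$. For a real parameter $n\geq1$, the scaled weight is
\[
\W_n(x,s;y,t)=n^{-1/3}\,W\big((n^{2/3}x,ns),(n^{2/3}y,nt)\big).
\]
In the planar model, $\W_n$ converges to the directed landscape $\L$, a random continuous function on $\Rd=\{(x,s;y,t):s<t\}$. For a lattice $\Gamma$ in the scaled plane, let $\W_n^\Gamma$ be the scaled weight when the Poisson points in a fundamental domain of $\Gamma$ are repeated $\Gamma$-periodically. Convergence in law of functions will always refer to uniform convergence on compact sets.

\begin{theorem}\label{t:torus}
For every lattice $\Gamma\subset\R^2$ there is a random continuous function $\L^\Gamma$ on $\Rd$ such that $\W_n^{\Gamma_n}\to\L^\Gamma$ in law whenever $n\to\infty$ and the lattices $\Gamma_n$ converge to $\Gamma$.
\end{theorem}

We call $\L^\Gamma$ the \emph{directed landscape on the torus} $\R^2/\Gamma$. Our construction realizes it as a measurable function of one planar landscape.

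\subsubsection{The polygon near a typical direction}
Now set $n=V^{3/5}$, so that $\Lambda$ has covolume one in scaled coordinates. Thus $n^{1/3}=2^{-1/5}N^{2/5}$ and $n^{2/3}=2^{-2/5}N^{4/5}$. Let $\Theta$ be uniform on $I$ and independent of $\Pi$.

\begin{theorem}\label{t:law}
Let $\Gamma$ have the Haar probability law on lattices of covolume one, and, given $\Gamma$, sample $\L^\Gamma$. Almost surely, there is a unique concave function $\beta:\R\to\R$ such that
\begin{equation}\label{e:beta}
t\,\beta(x/t)=\max_{p\in\R^2}\L^\Gamma\big(p;p+(x,t)\big)\qquad\text{for all }(x,t)\in\Gamma\text{ with }t>0 .
\end{equation}
\begin{itemize}
\item[(a)] As $N\to\infty$, the process $h\mapsto n^{2/3}D_N(\Theta+hn^{-1/3})$ converges in law to $h\mapsto\beta(h)+h^2$.
\item[(b)] Almost surely, $\beta$ is piecewise linear, with finitely many corners in each bounded interval.
\item[(c)] For $\delta>0$, we have $\P(|\beta(0)|<\delta)\leq C\delta^{1/2}$.
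\end{itemize}
In particular, $N^{4/5}D_N(\Theta)$ converges in law to a random variable that is almost surely finite and nonzero.
\end{theorem}

\subsubsection{The longest facet and the greatest error}
The extremes do not occur at the typical scales, even up to logarithms.

\begin{theorem}\label{t:extreme}
With probability tending to one as $N\to\infty$,
\[
N^{2/3}(\log N)^{-2/3}\max_{\theta\in I}|D_N(\theta)|\in[c,C],
\]
and the length of the longest facet, multiplied by $N^{1/3}(\log N)^{-1/3}$, also lies in $[c,C]$.
\end{theorem}

We also record a bound for a given direction, which shows how arithmetic enters. Let $B(w,r)=[-w,w]\times[-r,r]$. Define $R_N(\theta)$ to be the least $r$ for which, in frame $\theta$, the box $B(r^{2/3},r)$ contains a nonzero vector of $\Lambda$. For $\theta\in I$, we have $cN\leq R_N(\theta)\leq V^{3/5}$, the upper bound being Minkowski's theorem.

\begin{proposition}\label{p:fixed}
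Let $\theta\in I$ and $R=R_N(\theta)$. For $p\geq1$ and $1\leq\kappa\leq R$,
\[
\P\big(|D_N(\theta)|\geq\kappa R^{-2/3}\big)\leq C_p\,N^2R^{-5/3}\kappa^{-p}.
\]
\end{proposition}

If $e^{2\theta}$ is badly approximable, as the golden ratio is, then $R_N(\theta)\geq c_\theta N^{6/5}$, and $N^{4/5}D_N(\theta)$ is tight. If $e^{2\theta}$ is rational, then $R_N(\theta)$ has order $N$. It is such directions that produce the lower bounds in Theorem \ref{t:extreme}.

\subsection{Some remarks on the proofs}
Each corner is carried by a closed geodesic that does not use any point of the torus twice. If this curve has length $T$, its strands are on average $V/T$ apart. When this spacing is much less than $T^{2/3}$, the strands compete for points, and the curve collects too few of them to be a geodesic. The threshold is $T=V^{3/5}$, which has order $N^{6/5}$. There are about $N^{2/5}$ lattice vectors of at most this length, and the relative fluctuation at this length is $T^{-2/3}$, which has order $N^{-4/5}$.

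Longer corners do occur, in directions where the lattice has an unusually short vector. A lattice point count shows that they do not change the order of $\Cor_N$. The curvature of the hyperbola then turns each upper bound into a lower bound: a polygon with few sides cannot be too close to it, and a polygon that is close to it must have many sides.

For Theorem \ref{t:torus}, we show that the planar landscape is determined by its restrictions to the cells of a grid. The cells can then be reassembled into a torus. The Haar law in Theorem \ref{t:law} comes from the equidistribution of horocycles.

\subsection{Periodization, phase separation and KPZ}
Periodic approximation is a basic device in stochastic homogenization. For Hamilton--Jacobi equations, whose effective Hamiltonian is dual to a limit shape, Cardaliaguet and Souganidis \cite{CS15} proved that it converges and bounded its error. We know of no earlier determination of the true exponent in a model of the KPZ class.

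The deterministic features of periodic shapes are classical. Corners in rational directions are a theme of Aubry--Mather theory \cite{AL83,M90}, from which we borrow an uncrossing argument. Babenko and Balacheff \cite{BB06} showed that the stable unit ball of a finite weighted graph is a polytope whose vertices come from simple cycles. Lemma \ref{l:polygon} is a directed version of these facts.

KPZ models that are periodic in space only, with fresh randomness as time advances, have been much studied; see \cite{BL18,SS22,ACS26}. Their shape functions are deterministic. The gluing in \cite{ACS26} couples planar landscapes in thin time slabs that are independent of one another, and a torus has no such slicing. Our route is closer to the theory of noises \cite{SS11,HP24}. Proposition \ref{p:cells} is a variant, for oblique grids, of the two-dimensional noise property established by Ganguly, Ginsburg and Himwich \cite{GGH26}. We give a direct proof of the form that we need. The use of the BK inequality to limit the number of disjoint good paths follows \cite{BHS22,BGHH22}. The passage from a random direction to a random lattice follows the work of Marklof and Str\"ombergsson on the Lorentz gas \cite{MS10}.

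Finally, dilate the polygon by $N$. By Theorem \ref{t:extreme}, its longest side has order $N^{2/3}(\log N)^{1/3}$, and its greatest distance from the hyperbola has order $N^{1/3}(\log N)^{2/3}$. These are the exponent pairs found by Hammond \cite{H12} for droplets in random cluster models, and by Hammond and Sarkar \cite{HS20} for polymers. In those problems, the extreme and typical scales differ by logarithms. Here the typical scales are $N^{3/5}$ and $N^{1/5}$.

We expect that $N^{-2/5}\Cor_N$ converges to a constant, and that the exponents hold across the KPZ class. We do not prove either statement.

\subsection{Organization}
Section \ref{s:inputs} states the results that we cite, and Section \ref{s:tools} develops some general tools. Sections \ref{s:fixed} and \ref{s:corners} prove Proposition \ref{p:fixed} and Theorem \ref{t:corners}. Sections \ref{s:torus}, \ref{s:law} and \ref{s:extreme} prove Theorems \ref{t:torus}, \ref{t:law} and \ref{t:extreme} in turn.

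\section{Inputs from integrable probability and homogeneous dynamics}\label{s:inputs}
For $z\succ0$, let $|z|=(z_1z_2)^{1/2}$. This equals $(t^2-x^2)^{1/2}$ in every frame. We write $\|z\|$ for the Euclidean norm; the norms in the various frames $\theta\in I$ are uniformly comparable. Let $X_s$ be the planar passage time across a square of side $s$. Then $X(u,u+z)$ has the law of $X_{|z|}$.

\begin{theorem}\label{t:tails}
The following hold in the planar model.
\begin{itemize}
\item[(a)] As $s\to\infty$, $s^{-1/3}(X_s-2s)$ converges to the GUE Tracy--Widom law, whose support is $\R$.
\item[(b)] For $s,y>0$, $\ \P(X_s\leq2s-ys^{1/3})\leq C\exp\{-cy^{3/2}\}$.
\item[(c)] For $s,y>0$, $\ \P(X_s\geq2s+y)\leq\exp\{-c\min(y^{3/2}s^{-1/2},y)\}$.
\item[(d)] For large $s$ and $k$, the probability that some geodesic from $(0,0)$ to $(0,s)$, in frame coordinates, leaves $\{|x|<ks^{2/3}\}$ is at most $2\exp\{-ck^3\}$.
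\end{itemize}
\end{theorem}

Part (a) is from \cite{BDJ99}. Part (b) is from \cite{LMS02}, in the form recorded in \cite[Theorem 2.2]{HS20}; it is trivial for bounded $s$. Part (d) is \cite[Theorem 2.6]{HS20}. For (c), Sepp\"al\"ainen \cite{S98} proved that $-s^{-1}\log\P(X_s\geq as)$ converges to $U(a)=2a\cosh^{-1}(a/2)-2(a^2-4)^{1/2}$ for $a\geq2$. Superadditivity then gives $\P(X_s\geq as)\leq e^{-sU(a)}$ for every $s$, and $U(2+b)\geq c\min(b^{3/2},b)$.

\begin{theorem}[{\cite[Theorem 1.7]{DV21}}]\label{t:DV}
In the planar model, $\W_n\to\L$ in law.
\end{theorem}

The \emph{length} in $\L$ of a continuous path $\pi:[s,t]\to\R$ is the infimum of $\sum_i\L(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i)$ over partitions of $[s,t]$. A path from $p$ to $q$ is a geodesic if its length is $\L(p;q)$. The next facts are from \cite[Sections 10 and 12]{DOV22}.

\begin{theorem}\label{t:DOV}
The law of $\L$ is translation invariant. Its restrictions to time slabs with disjoint interiors are independent, and $\L(x,s;y,t)=\max_z[\L(x,s;z,r)+\L(z,r;y,t)]$ for $s<r<t$. There is a random variable $\Xi$, with all moments finite, such that for every $u=(x,s;y,t)\in\Rd$,
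\begin{equation}\label{e:shape}
\Big|\L(u)+\frac{(y-x)^2}{t-s}\Big|\leq\Xi\,(t-s)^{1/3}\log^{4/3}\Big(\frac{2(\|u\|+2)}{t-s}\Big)\log^{2/3}(\|u\|+2).
\end{equation}
Between given endpoints there is almost surely a unique geodesic. For each $\alpha<2/3$, its $\alpha$-H\"older norm has all moments finite.
\end{theorem}

\begin{theorem}[{\cite[Section 5]{MS10}}]\label{t:equi}
Let $s$ be a real random variable with a density. As $\alpha\to\infty$, the pair formed by $s$ and the lattice
\[
\begin{pmatrix}\alpha&0\\0&\alpha^{-1}\end{pmatrix}\begin{pmatrix}1&-s\\0&1\end{pmatrix}\Z^2
\]
converges in law to $(s,\Gamma)$, where $\Gamma$ is Haar distributed and independent of $s$.
\end{theorem}

We also use two correlation inequalities for Poisson processes. The Harris inequality says that decreasing events are positively correlated. The BK inequality \cite{B96} says that an increasing event of probability $q$ has $k$ disjoint witnessing sets of points with probability at most $q^k$.

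\section{Basic tools}\label{s:tools}

\subsection{Loops and corners}
Let $v\in\Lambda$ with $v\succ0$. A \emph{loop} of class $v$ and energy $k\geq1$ is a sequence $z_0\prec\dots\prec z_k=z_0+v$ in $\Pi_N$. It is \emph{simple} if $z_0,\dots,z_{k-1}$ are distinct modulo $\Lambda$. Let $M(v)$ be the greatest energy of a simple loop of class $v$, or zero if there is none. Thus $M(v)\leq m_N$, where $m_N$ is the number of points on the torus.

\begin{lemma}\label{l:polygon}
The function $g_N$ exists, and it is monotone, concave, homogeneous and piecewise linear.
\begin{itemize}
\item[(a)] For each corner $\theta$, some $v\in\Lambda$ in direction $\theta$ satisfies $M(v)=g_N(v)>0$.
\item[(b)] For $v\in\Lambda$ with $v\succ0$, we have $g_N(v)=\max_uX_N(u,u+v)$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $X_N(0,\cdot)$ is monotone, grows at most linearly, and is superadditive on $\Lambda$. Fekete's lemma gives the limit in lattice directions. Monotonicity extends it to all directions, and shows that it does not depend on the starting point. The limit is homogeneous and superadditive, hence concave. Repeating a chain periodically shows that $g_N(v)\geq X_N(u,u+v)$ for $v\in\Lambda$. In particular, $g_N(v)\geq M(v)$.

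(a) Let $\mathcal Q$ be the set of $\lambda\in[0,\infty)^2$ such that $\lambda\cdot v\geq M(v)$ for all $v$. We claim that
\[
g_N(z)=\min_{\lambda\in\mathcal Q}\lambda\cdot z .
\]
Every supporting linear function of $g_N$ belongs to $\mathcal Q$. Conversely, let $\lambda\in\mathcal Q$. A loop that is not simple splits into two shorter loops, whose classes and energies add. Hence every loop of class $v$ has energy at most $\lambda\cdot v$. A chain from $0$ to $kz$ can be closed to a loop whose class is coordinatewise at most $kz+(2N,2N)$. So $g_N(z)\leq\lambda\cdot z$, proving the claim.

For each $j\in\{1,\dots,m_N\}$, the set $\{v:M(v)\geq j\}$ has finitely many minimal elements in the coordinatewise order. The constraints given by these elements imply all the others. Hence $\mathcal Q$ is a polyhedron and $g_N$ is piecewise linear. At a corner $z$, the minimum is attained along an edge of $\mathcal Q$ orthogonal to $z$. This edge lies on a line $\lambda\cdot v=M(v)>0$. Then $v$ is parallel to $z$, and $g_N(v)=M(v)$.

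(b) Use the frame in which $v=(0,T)$. View a geodesic from $0$ to $kv$ as a function $\gamma$ of time, and extend it with period $kT$. Let $\eta_1\leq\dots\leq\eta_k$ be the pointwise order statistics of the functions $\gamma(\cdot+jT)$, $0\leq j<k$. Each $\eta_i$ has period $T$ and slopes in $(-1,1)$. Counted with multiplicity, their graphs carry at least $X_N(0,kv)$ points of $\Pi_N$ during $[0,T)$. So one of them shows that $\max_uX_N(u,u+v)\geq k^{-1}X_N(0,kv)$. Let $k\to\infty$.
\end{proof}

The next lemma expresses the curvature of the hyperbola.

\begin{lemma}\label{l:curv}
Let $0<a\leq1$. A facet on which $|D_N|\leq a$ has length at most $4a^{1/2}$. The set $\{\theta\in I:|D_N(\theta)|\leq a\}$ has measure at most $8a^{1/2}(\Cor_N+1)$.
\end{lemma}

\begin{proof}
On a facet, $f(\theta)=g_N(e_\theta)$ satisfies $f''=f\geq0$. So $\{|f-2|\leq a\}$ meets the facet in at most two intervals. On such an interval, of length $\ell$ say, we have $f''\geq1$. Thus $\ell^2/8\leq2a$.
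\end{proof}

\subsection{A maximal inequality}
In the planar model, set
\[
Z(w,r)=r^{-1/3}\sup\Big\{W(u,v)+\frac{(\Delta x)^2}{8r}\ :\ u\prec v\text{ in }B(w,r)\Big\}.
\]
Bounds on such suprema are standard tools; compare \cite[Theorem 2.3]{HS20} and the maximal inequality of \cite{DV21}. We need a version in which the times of both endpoints are free.

\begin{lemma}\label{l:max}
For $r\geq1$, $w\geq r^{2/3}$ and $\kappa\geq0$,
\[
\P\big(Z(w,r)>\kappa\big)\leq Cw^2r^{-4/3}\exp\big\{-c\min(\kappa^{3/2},\kappa r^{1/3})\big\}.
\]
\end{lemma}

\begin{proof}
Cover the box by at most $Cwr^{-2/3}$ open strips $(a-\omega,a+\omega)\times(-3r/2,3r/2)$, where $\omega=r^{2/3}/4$. Fix two such strips $S$ and $S'$, with centres $a$ and $a'$. Let $A=(a,-2r)$ and $A'=(a',2r)$. For $u\in S$, we have $A\prec u$, and $|u-A|$ differs from the time increment by at most $r^{1/3}$. By Theorem \ref{t:tails}(b), there is $C_1$ such that $W(A,u)\geq-C_1r^{1/3}$ with probability at least one-half. The same holds for $W(v,A')$ when $v\in S'$. We claim that, for any real $y$,
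\begin{equation}\label{e:levy}
\P\big(W(u,v)>y\text{ for some }u\in S,\ v\in S'\big)\leq4\,\P\big(W(A,A')>y-2C_1r^{1/3}\big).
\end{equation}
The left-hand event is unchanged if $u$ and $v$ are required to be rational. By monotone convergence, we may thus restrict them to finite sets. List the candidates $u$ in order of decreasing time, and consider the first for which a suitable $v$ exists. The event that this is a given $u$ depends only on points at or after the time of $u$. So it is independent of $W(A,u)$. By superadditivity, we may replace $u$ by $A$ at the cost of a factor of two in probability and $C_1r^{1/3}$ in weight. Listing the candidates $v$ in order of increasing time, we replace $v$ by $A'$ in the same way. This proves \eqref{e:levy}.

We may assume that $A\prec A'$, since otherwise there are no ordered pairs. Let $s=|A'-A|$, so that $2s\leq8r-(a'-a)^2/(4r)$. For $u\in S$ and $v\in S'$,
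\[
\frac{(\Delta x)^2}{8r}\leq\frac{(a'-a)^2}{4r}+r^{1/3}.
\]
Apply \eqref{e:levy} with $y=(\kappa-1)r^{1/3}-(a'-a)^2/(4r)$. The contribution of $S$ and $S'$ is then at most $4\,\P\big(X_s>2s+(\kappa-1-2C_1)r^{1/3}\big)$. Since $s\leq4r$, Theorem \ref{t:tails}(c) and a sum over pairs of strips finish the proof.
\end{proof}

\subsection{Cutting a chain into crossings}\label{ss:cut}
Fix a frame. Call $(w,r)$ \emph{admissible} if $B(2w,2r)$ contains no nonzero vector of $\Lambda$. Every translate of $B(w,r)$ then embeds in the torus, so the restriction of $\Pi_N$ to it is a Poisson process.

Choose a maximal family of points $z_i$ such that $z_i-z_j\notin B(w/2,r/2)+\Lambda$ for $i\neq j$. Let $B_i=z_i+B(w,r)$, and call $z_i+B(w/2,r/2)$ the \emph{core} of $B_i$. The cores cover the torus. The sets $z_i+B(w/4,r/4)$ are disjoint on the torus, so there are at most $4V/(wr)$ boxes. Define $Z_i$ as we defined $Z(w,r)$, but for the box $B_i$, and using only chains in $\Pi_N\cap B_i$. Then $Z_i$ is stochastically dominated by $Z(w,r)$.

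A \emph{crossing} of $B_i$ consists of a point $u$ in the core, a point $v\succ u$ on the boundary of $B_i$, and a possibly empty chain in $\Pi_N\cap B_i$ from $u$ to $v$. Every crossing has $\Delta t\leq2r$, and it has either $\Delta t\geq r/2$ or $|\Delta x|\geq w/2$.

Any chain in $\Pi_N$ with given endpoints can be cut into crossings, as follows. Choose a $\Lambda$-translate of some $B_i$ whose core contains the starting point. Follow the polygonal path until it reaches the boundary of this box, cut it there, and repeat. A point of the chain at a cut is assigned to the later piece. We obtain a sequence of crossings, followed by at most one further piece that lies in a box. The weights of the pieces add up to the weight of the chain.

\section{The error in a given direction: Proof of Proposition \ref{p:fixed}}\label{s:fixed}
We work in frame $\theta$, where $D_N(\theta)=g_N(0,1)-2$. The two signs are treated separately.

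\begin{lemma}\label{l:upper}
Let $r,\kappa\geq1$ and $w=6\kappa^{1/2}r^{2/3}$, and suppose that $(w,r)$ is admissible. Outside an event of probability at most $CVr^{-5/3}\kappa^{1/2}\exp\{-c\min(\kappa^{3/2},\kappa r^{1/3})\}$,
\[
g_N(x,t)\leq(2+2\kappa r^{-2/3})\,t\qquad\text{for all }(x,t)\succ0 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:max}, every $Z_i$ is at most $\kappa$ outside such an event. Cut a chain of duration $T$ into crossings. Each piece has weight at most $\kappa r^{1/3}$. A crossing with $|\Delta x|\geq w/2$ has weight at most $\kappa r^{1/3}-w^2/(32r)\leq0$. There are at most $2T/r+1$ other pieces. Hence the weight of the chain is at most $\kappa r^{1/3}(2T/r+1)$, and the lemma follows as $T\to\infty$.
\end{proof}

\begin{lemma}\label{l:lower}
Let $\theta\in I$, and let $D_N(\theta)^-$ be the negative part of $D_N(\theta)$.
\begin{itemize}
\item[(a)] For each $p\geq1$, the $L^p$ norm of $R_N(\theta)^{2/3}D_N(\theta)^-$ is at most $C_p$.
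\item[(b)] For $\kappa>0$, we have $\P\big(N^{2/3}D_N(\theta)^->\kappa\big)\leq C\exp\{-c\kappa^{3/2}\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(w,r)$ be admissible. Consider the greatest weight of a chain from $(0,jr)$ to $(0,(j+1)r)$ within $\{|x|\leq w\}$, and let $r^{1/3}Y_j$ be its negative part. The $Y_j$ are identically distributed, with the law that they have in the planar model. Concatenation gives
\[
r^{2/3}D_N(\theta)^-\leq\liminf_k\frac1k\sum_{j<k}Y_j .
\]
By the inequalities of Fatou and Jensen, $\E\,\phi(r^{2/3}D_N(\theta)^-)\leq\E\,\phi(Y_0)$ for every convex increasing $\phi\geq0$.

For (b), take $w=r=c_0N$, with $c_0$ small enough to ensure admissibility. The constraint $|x|\leq w$ is then vacuous. Use Theorem \ref{t:tails}(b) with $\phi(y)=\exp\{c'y^{3/2}\}$ and $c'$ small.

For (a), take $r=R_N(\theta)/3$ and $w=r^{2/3}$. This pair is admissible. We have $Y_0\leq2r^{2/3}$, so consider a large $y\leq2r^{2/3}$. Divide the segment from $(0,0)$ to $(0,r)$ into $m=\lceil y\rceil$ parts of length $s=r/m\geq r^{1/3}/3$. Since $w=m^{2/3}s^{2/3}$, the planar geodesic for a given part leaves $\{|x|\leq w\}$ with probability at most $2e^{-cm^2}$. Its weight is less than $-yr^{1/3}/m=-ym^{-2/3}s^{1/3}$ with probability at most $C\exp\{-cy^{1/2}\}$. Hence $\P(Y_0>y)\leq Cy\exp\{-cy^{1/2}\}$, and all moments of $Y_0$ are bounded.
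\end{proof}

\begin{proof}[Proof of Proposition \ref{p:fixed}]
Since $N^2R^{-5/3}\geq2$, we may assume that $\kappa\geq27$. Lemma \ref{l:lower}(a) handles negative values of $D_N(\theta)$. For positive values, apply Lemma \ref{l:upper} with $\kappa'=(\kappa/27)^{2/3}$ in place of $\kappa$, and with $r=R\,(13\sqrt{\kappa'})^{-3/2}$. Then $r\geq1$, $2r<R$ and $2w<R^{2/3}$, so the lemma applies. It gives
\[
D_N(\theta)\leq26(\kappa')^{3/2}R^{-2/3}<\kappa R^{-2/3},
\]
outside an event of probability at most $CVR^{-5/3}(\kappa')^{7/4}e^{-c\kappa'}$.
\end{proof}

\section{Exponent $2/5$ for the number of corners: Proof of Theorem \ref{t:corners}}\label{s:corners}
The upper bound is the main task. We first show that a long simple loop loses weight at a definite rate. Write $t(v)$ for the time coordinate of $v$.

\begin{lemma}\label{l:simple}
There are constants $A\geq1$ and $r_0$ with the following property. Fix a frame, and suppose that $r\geq r_0$ and that $(Ar^{2/3},r)$ is admissible. Then there is a random variable $Y\geq0$, whose $L^p$ norm is at most $C_p$ for each $p$, such that
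\[
M(v)-2t(v)\leq Vr^{-4/3}\,Y-\tfrac12r^{-2/3}\,t(v)\qquad\text{for all }v\in\Lambda\text{ with }v\succ0 .
\]
\end{lemma}

\begin{proof}
Use the boxes of Section \ref{ss:cut} with $w=Ar^{2/3}$. Call a crossing \emph{heavy} if its weight exceeds $-r^{1/3}$. A crossing has $\Delta t\geq r^{1/3}/2$, so a heavy crossing contains a Poisson point. We claim that a given box has no heavy crossing with probability at least a constant $p_0>0$. It suffices to prove this for the planar model and the box $B(w,r)$.

A crossing that ends on a vertical side has weight at most $r^{1/3}(Z(w,r)-A^2/32)$. By Lemma \ref{l:max}, we can fix $A$ so large that, with probability at least one-half, none of these is heavy.

The other crossings end on the top. After scaling with $n=r$, their endpoint pairs lie in a fixed compact subset of $\Rd$. At each point of this set, $\L$ has a shifted and scaled Tracy--Widom law, so it is less than $-2$ with positive probability. By continuity, the point has a compact neighbourhood on which $\sup\L<-1$ with positive probability. Finitely many of these neighbourhoods cover the set. By Theorem \ref{t:DV}, for each of them the event $\{\sup\W_r<-1\}$ has probability bounded below when $r\geq r_0$. All the events that we have listed are decreasing, so the Harris inequality proves the claim.

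Let $\nu_i$ be the greatest number of heavy crossings of $B_i$ whose chains are disjoint. By the BK inequality, $\P(\nu_i\geq k)\leq(1-p_0)^k$. Together with Lemma \ref{l:max}, this bounds every moment of $Y_i=(\nu_i+1)(Z_i^++1)$.

Now cut a simple loop of class $v$ into crossings. There are at least $t(v)/(2r)-1$ of them. Those assigned to translates of one box $B_i$ have disjoint chains modulo $\Lambda$, because the loop is simple. Add $r^{1/3}$ to the weight of each crossing. The result is positive for at most $\nu_i$ crossings of $B_i$, and it is always at most $r^{1/3}(Z_i^++1)$. The last piece has weight at most $r^{1/3}\max_iZ_i^+$. Therefore
\[
M(v)-2t(v)\leq r^{1/3}\Big(\sum_iY_i-\frac{t(v)}{2r}\Big).
\]
This also holds when $M(v)=0$. There are at most $4Vr^{-5/3}$ boxes, so we may take $Y=V^{-1}r^{5/3}\sum_iY_i$.
\end{proof}

For $v\in\Lambda$ with direction $\theta\in I$, define
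\[
J(v)=|v|\,R_N(\theta)^{2/3}/V .
\]
Roughly speaking, this is the number of times that a loop of class $v$ crosses the largest box of KPZ shape that embeds in the torus.

\begin{lemma}\label{l:crowd}
If $|v|\leq N^4$, then $\P\big(M(v)=g_N(v)\big)\leq CJ(v)^{-3}$.
\end{lemma}

\begin{proof}
Use the frame in which $v=(0,T)$, and write $R=R_N(\theta)$ and $J=J(v)$. We may assume that $J$ is large. Set $r=RJ^{-1/10}$, so that $(Ar^{2/3},r)$ is admissible. Since $J\leq N^3$ and $R\geq cN$, we also have $r\geq r_0$. Lemma \ref{l:simple} gives
\[
R^{2/3}\Big(\frac{M(v)}{T}-2\Big)\leq J^{1/15}\Big(YJ^{-14/15}-\frac12\Big).
\]
If $M(v)=g_N(v)$, then the left side equals $R^{2/3}D_N(\theta)$. In that case, either $Y\geq J^{14/15}/4$ or $R^{2/3}D_N(\theta)^-\geq J^{1/15}/4$. Both variables have bounded moments of every order, the second by Lemma \ref{l:lower}(a). Apply Markov's inequality.
\end{proof}

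\begin{proof}[Proof of Theorem \ref{t:corners}: upper bounds]
By Lemma \ref{l:polygon}(a), it suffices to bound the mean number of $v\in\Lambda$, with direction in $I$, for which $M(v)=g_N(v)>0$. We use the elementary estimates
\begin{equation}\label{e:count}
\#\{u\in\Lambda:0<\|u\|\leq\ell\}\leq\frac{C\ell^2}{N^2},\qquad\sum_{u\in\Lambda:\,0<\|u\|\leq\ell}\frac1{\|u\|}\leq\frac{C\ell}{N^2}.
\end{equation}

There are at most $CN^{2/5}$ classes with $|v|\leq V^{3/5}$.

Next consider $|v|>N^4$. If $m_N\geq1$, there is a loop of class $(N,N)$, and so $g_N(v)\geq\min(v_1,v_2)/N$. Since $M(v)\leq m_N$, a class that we are counting has $|v|\leq Cm_NN$. These classes therefore contribute at most $C\,\E[m_N^2;\,m_N\geq cN^3]$. This tends to zero, because $m_N$ is Poisson with mean $N^2$.

For the remaining classes, let $T\geq V^{3/5}$ and $J\geq1$. We count the $v$ with $T\leq|v|<2T$ and $J(v)\leq J$. In the frame of such a $v$, with $R=R_N(\theta)$, the box $B(R^{2/3},R)$ contains a primitive vector $u\in\Lambda$. We have $R\leq|v|$ and $R^{2/3}\leq JV/T$. Hence
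\[
\|u\|\leq C\min\big\{T,(JV/T)^{3/2}\big\},\qquad|\det(u,v)|\leq R^{2/3}|v|\leq JV,
\]
where the determinant is computed in frame coordinates and is a multiple of $V$. For given $u$, the vector $v$ thus lies on one of at most $2J+1$ lattice lines parallel to $u$. Each line contains at most $CT/\|u\|$ candidates. By \eqref{e:count}, the number of $v$ is at most
\[
CJT\,(JV/T)^{3/2}\,V^{-1}=CJ^{5/2}(V/T)^{1/2}.
\]
Let $J$ and $TV^{-3/5}$ run over the nonnegative powers of two. By Lemma \ref{l:crowd}, the mean contribution of these classes is at most
\[
C\sum_T\sum_JJ^{-1/2}(V/T)^{1/2}\leq CV^{1/5}\leq CN^{2/5}.
\]
This proves that $\E\,\Cor_N\leq CN^{2/5}$. Markov's inequality gives the upper bound in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:corners}: lower bounds]
Let $\rho=\e N^{6/5}$ with $\e\leq1$. If $R_N(\theta)\leq\rho$, then some nonzero $u\in\Lambda$ with $\|u\|\leq C\rho$ has $|x|\leq\rho^{2/3}$ in frame $\theta$. Since $\rho^{2/3}=o(N)$, this forces $u_1u_2>0$. By \eqref{e:frame}, the coordinate $x$ of $u$ is then monotone in $\theta$, with derivative at least $c\|u\|$ in absolute value. So a given $u$ accounts for a set of $\theta$ of measure at most $C\rho^{2/3}/\|u\|$. By \eqref{e:count},
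\[
\P\big(R_N(\Theta)\leq\e N^{6/5}\big)\leq C\e^{5/3}.
\]
With Proposition \ref{p:fixed}, this shows that $N^{4/5}D_N(\Theta)$ is tight. By Markov's inequality, for large $\kappa$ it is then very likely that $|D_N|\leq\kappa N^{-4/5}$ on at least half of $I$. On that event, Lemma \ref{l:curv} gives
\[
\Cor_N+1\geq\tfrac1{16}|I|\,\kappa^{-1/2}N^{2/5}.
\]
The lower bounds in probability and in mean follow.
\end{proof}

\section{The directed landscape on a torus: Proof of Theorem \ref{t:torus}}\label{s:torus}
This section uses scaled coordinates, and neighbourhoods are taken in the supremum norm. For an open set $U\subset\R^2$, let $\L_U(p;q)$ be the supremum of the lengths of $1/2$-H\"older paths from $p$ to $q$ whose graphs lie in $U$. This is a Borel function of $\L$, because these paths form a $\sigma$-compact set and length is upper semicontinuous jointly in the path and in $\L$.

We first show that $\L_U$ depends only on the Poisson points in $U$. We then show that these restrictions determine $\L$, and finally we glue them together.

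\subsection{Locality}
Let $K\subset\R^2$ be compact, let $\delta$ be small, and let $n\geq\delta^{-1}$. Apply Lemma \ref{l:max} with $r=n\delta$ and $\kappa=\delta^{-1/6}$ to $O(\delta^{-1})$ boxes of scaled width $O(1)$. Outside an event of probability at most $C_K\exp\{-c\delta^{-1/6}\}$, the planar model satisfies
\begin{equation}\label{e:short}
\W_n(p;q)\leq\delta^{1/6}-\frac{(\Delta x)^2}{8\delta}\qquad\text{for all ordered }p,q\in K\text{ with }\Delta t\leq\delta .
\end{equation}
Fix $d>0$ and put $b=d^2/(16\delta)$. Suppose that \eqref{e:short} holds, that $\delta<d$ is small, and that $K$ contains the $d$-neighbourhood of $p$. Then, whenever $|\Delta x|\leq d$ and $\Delta t\leq\delta$,
\begin{equation}\label{e:confine}
\W_n(p;q)>-b\quad\Longrightarrow\quad\text{all geodesics from $p$ to $q$ stay within distance $d$ of $p$}.
\end{equation}
Indeed, splitting a geodesic at a point at horizontal distance $d$ from $p$ would give $\W_n(p;q)\leq2\delta^{1/6}-2b\leq-b$.

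\begin{proposition}\label{p:local}
Let $\Pi_n^1$ and $\Pi_n^2$ be coupled planar Poisson processes whose scaled weights converge jointly in law to $(\L^1,\L^2)$. Let $U$ be open, and suppose that, on each compact subset of $U$, the two processes agree for all large $n$. Then $\L^1_U=\L^2_U$ almost surely.
\end{proposition}

\begin{proof}
Let $K\subset U$ be compact, and choose $d$ so that its closed $d$-neighbourhood lies in $U$. Suppose that \eqref{e:short} holds on this neighbourhood for both processes. By \eqref{e:confine},
\[
\max\{\W^1_n(p;q),-b\}=\max\{\W^2_n(p;q),-b\}\qquad\text{when }p\in K,\ |\Delta x|\leq d,\ \Delta t\leq\delta .
\]
This is a closed condition. So it holds for $\L^1$ and $\L^2$ with probability at least $1-C\exp\{-c\delta^{-1/6}\}$. By the Borel--Cantelli lemma, it almost surely holds for all small dyadic $\delta$.

Consider a $1/2$-H\"older path in $K$. By \eqref{e:shape}, the terms in the sums that define its length are bounded below, uniformly over partitions. For fine partitions, the truncation at $-b$ therefore has no effect, and the sums for $\L^1$ and $\L^2$ agree. Refining a partition can only decrease the sum, so the lengths agree. Now exhaust $U$ by compact sets.
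\end{proof}

\subsection{The cells of a grid determine the landscape}
Let $S$ be the union of two families of equally spaced parallel lines, in two different non-horizontal directions. The components of its complement are called \emph{cells}. Let $\O(\L)$ be the countable collection of values $\L_U(p;q)$, where $U$ is a cell and $p,q\in U$ are rational.

\begin{proposition}\label{p:cells}
There is a measurable map $\Phi$ such that $\L=\Phi(\O(\L))$ almost surely.
\end{proposition}

\begin{proof}
Fix $(p;q)\in\Rd$. For $a\in[0,1]$, let $F_a$ be the value of $\L$ when both endpoints are shifted horizontally by $a$, and let $\pi_a$ be the corresponding geodesic. Divide its lifetime at times $t_0<\dots<t_m$ with equal spacing $\delta$, and write $p_i=(\pi_a(t_i),t_i)$.

Let $\L_i$ be the restriction of $\L$ to the slab $[t_{i-1},t_i]$. Let $\O_i$ consist of the entries of $\O(\L)$ with both times in $(t_{i-1},t_i)$, so that $\O_i$ is a function of $\L_i$. Given all the $\O_i$, the $\L_i$ are still independent. Let $\L_i'$ be a conditionally independent copy of $\L_i$ given $\O_i$, and let $F_a^{(i)}$ be the result of substituting it for $\L_i$ in the composition law. The conditional Efron--Stein inequality gives
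\begin{equation}\label{e:ES}
\E\operatorname{Var}\big(F_a\mid\O(\L)\big)\leq\E\operatorname{Var}\big(F_a\mid\O_1,\dots,\O_m\big)\leq\sum_{i=1}^m\E\big[\big((F_a-F_a^{(i)})^+\big)^2\big].
\end{equation}
Using the points $p_j$ as a trial sequence for $F_a^{(i)}$, we find that
\[
F_a-F_a^{(i)}\leq\Delta_i:=\L_i(p_{i-1};p_i)-\L_i'(p_{i-1};p_i).
\]
The parabolic terms in \eqref{e:shape} cancel in this difference. With the moment bounds in Theorem \ref{t:DOV}, we get $\|\Delta_i\|_{20}\leq C\delta^{3/10}$, uniformly in $i$ and $a$.

Let $H_{i,a}$ be the event that the graph of $\pi_a$ meets $S$ during $[t_{i-1},t_i]$. We claim that $\Delta_i\leq0$ off this event. This part of the graph then lies in a single cell $U$. Choose rational points $p^k\to p_{i-1}$ and $q^k\to p_i$ in the open slab. By \eqref{e:shape}, the geodesics from $p^k$ to $q^k$ are uniformly bounded and equicontinuous. Any limit point is a geodesic from $p_{i-1}$ to $p_i$, and so it is part of $\pi_a$, by uniqueness. Hence these geodesics lie in $U$ for large $k$. Since $\L_i$ and $\L_i'$ have the same $\O_i$,
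\[
\L_i(p^k;q^k)=(\L_i)_U(p^k;q^k)=(\L_i')_U(p^k;q^k)\leq\L_i'(p^k;q^k).
\]
Letting $k\to\infty$ proves the claim.

The path $\pi_a$ has the law of $\pi_0+a$. The set of $a\in[0,1]$ for which $\pi_0+a$ meets $S$ during $[t_{i-1},t_i]$ has measure at most $C(\delta+\mathrm{osc}_i)$, where $\mathrm{osc}_i$ is the oscillation of $\pi_0$ on this interval. Hence $\int_0^1\P(H_{i,a})\,da\leq C\delta^{3/5}$. By \eqref{e:ES} and the inequalities of H\"older and Jensen,
\[
\int_0^1\E\operatorname{Var}\big(F_a\mid\O(\L)\big)\,da\leq\sum_{i=1}^m\int_0^1\|\Delta_i\|_{20}^2\,\P(H_{i,a})^{9/10}\,da\leq C\delta^{-1}\delta^{3/5}\delta^{27/50}.
\]
The right side tends to zero with $\delta$. So $F_a$ is almost surely a function of $\O(\L)$ for almost every $a$. By continuity, the same is true of $F_0=\L(p;q)$. A countable dense set of pairs $(p;q)$ determines $\L$.
\end{proof}

\subsection{Gluing}
\begin{proof}[Proof of Theorem \ref{t:torus}]
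Choose a basis of $\Gamma$ whose vectors are not horizontal, and let $F$ be the associated open fundamental parallelogram centred at the origin. Let $S$ be the grid of lines through $\frac14\Gamma$ parallel to the basis vectors. For $z\in\frac14\Gamma$, the \emph{chart} $z+F$ is a union of cells, up to grid lines. There are sixteen charts modulo $\Gamma$. Take a continuous partition of unity $\chi_z=\chi(\cdot-z)$, with $\chi$ supported in $\frac12\overline F$. Fix $d>0$ such that the $3d$-neighbourhood of $\frac12\overline F$ lies in $F$. Write $\Gamma_n=A_n\Gamma$, where the linear maps $A_n$ converge to the identity.

\emph{Step 1: the charts converge jointly.} Let $P_n$ and $P_n'$ be independent planar Poisson processes in scaled coordinates. Build the periodic process from $P_n\cap A_nF$. For each of sixteen representatives $z$, let $P_n^z$ equal the periodic process on $A_n(z+F)$, and $P_n'$ elsewhere. This is a planar Poisson process. For $\gamma\in\Gamma$, put $P_n^{z+\gamma}=P_n^z+A_n\gamma$. Write $\W_n^z$ for the scaled weight of $P_n^z$.

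By Theorem \ref{t:DV}, every subsequence has a further subsequence along which the weights of $P_n$, $P_n'$ and the sixteen $P_n^z$ converge jointly. Call the limits $\L$, $\L'$ and $\L^z$. Each is a directed landscape, and the first two are independent.

Let $U$ be a cell. On $A_nU$, the process $P_n^z$ agrees either with $P_n'$ or with $P_n+A_n\gamma$, for a fixed $\gamma\in\Gamma$. By Proposition \ref{p:local}, $\L^z_U$ equals the corresponding restriction of $\L'$ or of a translate of $\L$. Thus $\O(\L^z)$ is a fixed function of $(\L,\L')$. By Proposition \ref{p:cells}, so is $\L^z$. The joint limit law therefore does not depend on the subsequence or on $(A_n)$, and the whole sequence converges.

\emph{Step 2: an approximation by short steps.} Fix a compact set $\mathcal K\subset\Rd$, and let $T$ be the maximum of $\Delta t$ on it. Put
\[
w_n(p;q)=\sum_z\chi_z(A_n^{-1}p)\,\W_n^z(p;q),\qquad\W_n^{(m)}(p;q)=\sup\sum_{i=1}^mw_n(p_{i-1};p_i).
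\]
The supremum is over sequences $p=p_0,\dots,p_m=q$ that are equally spaced in time and have horizontal steps of size at most $d$. For each large fixed $m$, Step 1 shows that $\W_n^{(m)}$ converges in law, uniformly on $\mathcal K$. The limit is the continuous function $\L^{(m)}$ defined by the same formula from the $\L^z$, and the convergence is joint in $m$.

\emph{Step 3: the approximation is exact with high probability.} Let $\delta=T/m$ and $b=d^2/(16\delta)$, with $m$ and then $n$ large. Note that $b$ has order $m$, while $m\delta^{1/6}=o(m)$. Suppose that \eqref{e:short} holds for each of the sixteen fields $\W_n^z$ on a compact neighbourhood of its chart. The probability of this tends to one as $m\to\infty$, uniformly in $n\geq\delta^{-1}$. We claim that, on $\mathcal K$,
\begin{equation}\label{e:exact}
\max\{\W_n^{\Gamma_n},-b/2\}=\max\{\W_n^{(m)},-b/2\}.
\end{equation}

Take a geodesic of the periodic model. Cut it at the equally spaced times, and also whenever it has moved horizontally by $d$ since the last cut. Each piece lies in every chart that contributes to $w_n$ at its starting point. So its weight is at most the value of $w_n$ at its endpoints, which is at most $\delta^{1/6}-(\Delta x)^2/(8\delta)$. If there is a cut of the second kind, the total weight is at most $(m+1)\delta^{1/6}-2b\leq-b/2$. If there is none, the total weight is at most $\W_n^{(m)}$. This proves one inequality in \eqref{e:exact}.

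For the other, take a sequence allowed in the definition of $\W_n^{(m)}$. By \eqref{e:confine}, for each step and each contributing chart, either $\W_n^z\leq-b$ or the geodesic stays in the chart. So each step has $w_n\leq\max\{\W_n^{\Gamma_n},-b\}$. If some step has $w_n\leq-b$, the sum is at most $m\delta^{1/6}-b\leq-b/2$. Otherwise superadditivity bounds the sum by $\W_n^{\Gamma_n}(p;q)$. This proves \eqref{e:exact}.

\emph{Step 4: conclusion.} Use points on the straight line from $p$ to $q$, and apply \eqref{e:shape} to the sixteen landscapes. We see that $\L^{(m)}>-m^{3/4}$ on $\mathcal K$ with probability tending to one. The truncation in \eqref{e:exact} is therefore irrelevant, and
\[
\lim_m\,\limsup_n\,\P\big(\W_n^{\Gamma_n}\neq\W_n^{(m)}\text{ somewhere on }\mathcal K\big)=0 .
\]
It follows that $\L^{(m)}=\L^{(m')}$ on $\mathcal K$ with probability tending to one as $m,m'\to\infty$. Hence $\L^{(m)}$ converges in probability, uniformly on compact sets, to a continuous function $\L^\Gamma$. The last display then shows that $\W_n^{\Gamma_n}\to\L^\Gamma$ in law.
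\end{proof}

The periodic model does not involve $P_n'$. Running the proof with two independent choices of $P_n'$ thus shows that $\L^\Gamma$ is unchanged when $\L'$ is resampled. So $\L^\Gamma$ is a measurable function of $\L$ alone.

\section{Exponent $4/5$ and the limit law: Proof of Theorem \ref{t:law}}\label{s:law}
Recall that $n=V^{3/5}$, so that $N^2=2n^{5/3}$. By \eqref{e:frame}, the lattice $\Lambda$ in the scaled coordinates of frame $\theta$ is
\[
\Gamma_{N,\theta}=\begin{pmatrix}1&0\\n^{-1/3}&1\end{pmatrix}\begin{pmatrix}e^{-\theta}&0\\0&e^{\theta}\end{pmatrix}\begin{pmatrix}n/N&0\\0&N/n\end{pmatrix}\begin{pmatrix}1&-e^{2\theta}\\0&1\end{pmatrix}\Z^2 .
\]
Here $n/N\to\infty$, and the first matrix tends to the identity. By Theorem \ref{t:equi} and the invariance of Haar measure, $\Gamma_{N,\Theta}$ converges in law to a Haar distributed lattice $\Gamma$. By Skorokhod's theorem, we may suppose that this convergence is almost sure. Conditioning on the lattices and applying Theorem \ref{t:torus}, we find that the lattice and its scaled weight converge jointly in law to $(\Gamma,\L^\Gamma)$. Take a coupling in which this convergence, too, is almost sure.

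In frame $\Theta$, define the concave function
\[
\beta_N(h)=n^{2/3}\big(g_N(hn^{-1/3},1)-2\big),\qquad|h|<n^{1/3}.
\]
Let $(x,t)\in\Gamma$ with $t>0$, and let $(x_N,t_N)\in\Gamma_{N,\Theta}$ converge to it. Lemma \ref{l:polygon}(b) says that
\[
t_N\,\beta_N(x_N/t_N)=\max_p\W_n^{\Gamma_{N,\Theta}}\big(p;p+(x_N,t_N)\big).
\]
By periodicity, $p$ may be restricted to a fixed compact set. So the right side converges to the right side of \eqref{e:beta}. The ratios $x/t$ are dense in $\R$. By concavity, $\beta_N$ converges uniformly on compact sets to a concave function $\beta$, which satisfies \eqref{e:beta} and is determined by it.

(a) For $\eta=hn^{-1/3}$, we have $e_{\Theta+\eta}=\cosh\eta\cdot(\tanh\eta,1)$. Thus
\[
n^{2/3}D_N(\Theta+\eta)=2n^{2/3}(\cosh\eta-1)+\cosh\eta\cdot\beta_N(n^{1/3}\tanh\eta).
\]
This converges to $h^2+\beta(h)$, uniformly on compact sets.

(b) The corners of $\beta_N$ in $(-H,H)$ come from corners of $g_N$ within distance $2Hn^{-1/3}$ of $\Theta$. Apply Theorem \ref{t:corners} to a slightly larger interval than $I$. Since $\Theta$ is uniform and independent of $\Pi$, the mean number of these corners is at most $CHn^{-1/3}N^{2/5}\leq CH$. Among concave functions, being piecewise linear with at most $k$ corners in $(-H,H)$ is a closed condition. So $\beta$ fails it with probability at most $CH/k$. Let $k\to\infty$.

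(c) By Lemma \ref{l:curv} and Theorem \ref{t:corners},
\[
\P\big(n^{2/3}|D_N(\Theta)|<\delta\big)\leq8|I|^{-1}\delta^{1/2}n^{-1/3}\,(\E\,\Cor_N+1)\leq C\delta^{1/2}
\]
for large $N$. This bound passes to the limit by part (a). \qed

\section{Exponent pairs $(1/3,2/3)$ and $(2/3,1/3)$: Proof of Theorem \ref{t:extreme}}\label{s:extreme}
Let $\e_N=(N^{-1}\log N)^{2/3}$. We must show that the greatest error has order $\e_N$, and that the longest facet has order $\e_N^{1/2}$. Each assertion below holds with probability tending to one. Fix $c_0>0$ such that $(r,r)$ is admissible in every frame $\theta\in I$ when $r=c_0N$.

\subsection{Upper bounds}
Take a mesh of $O(N)$ directions $\theta_j$ in $I$ that includes its endpoints and has spacing at most $N^{-1}$. In each frame $\theta_j$, apply Lemma \ref{l:upper} with $r=c_0N$ and $\kappa=C_1(\log N)^{2/3}$, and also apply Lemma \ref{l:lower}(b). If $C_1$ is large, each failure probability is at most $N^{-2}$. So, for all $j$ and $\theta$,
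\[
g_N(e_\theta)\leq(2+C\e_N)\cosh(\theta-\theta_j),\qquad g_N(e_{\theta_j})\geq2-C\e_N .
\]
If $\theta\in[\theta_j,\theta_{j+1}]$, then $e_\theta=ae_{\theta_j}+a'e_{\theta_{j+1}}$, where $a,a'\geq0$ and $a+a'\geq1-N^{-2}$. Since $g_N$ is superadditive, we conclude that $\max_I|D_N|\leq C\e_N$. By Lemma \ref{l:curv}, every facet has length at most $C\e_N^{1/2}$.

\subsection{A large error in a rational direction}
Fix coprime positive integers $a$ and $a'$ such that the direction $\theta_*$ of $(a,a')$ lies in the interior of $I$. Work in frame $\theta_*$, where $v=N(a,a')$ becomes $(0,T)$, with $T$ of order $N$. The lattice $\Lambda$ lies on vertical lines with spacing $V/T$, which also has order $N$.

Let $m=\lfloor c_1\log N\rfloor$, $s=T/m$ and $x_j=3jN^{3/4}$. The rectangles
\[
[x_j-N^{3/4},x_j+N^{3/4}]\times[is,(i+1)s),\qquad0\leq i<m,\quad0\leq j\leq N^{1/5},
\]
embed disjointly in the torus, so they carry independent Poisson processes. Call a rectangle \emph{good} if it contains a chain from $(x_j,is)$ to $(x_j,(i+1)s)$ with weight at least $s^{1/3}$. By Theorem \ref{t:tails}(a) and (d), this has probability at least an absolute constant $p_1>0$. Choose $c_1$ so that $p_1^m\geq N^{-1/10}$. Then, with probability at least $1-\exp\{-N^{1/10}\}$, there is a $j$ for which all $m$ rectangles are good. Concatenating their chains and using Lemma \ref{l:polygon}(b), we obtain
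\[
D_N(\theta_*)\geq ms^{1/3}/T=(m/T)^{2/3}\geq c_2\e_N .
\]

\subsection{A long facet next to this direction}
In the same frame, let $\phi(h)=g_N(h,1)-2$. This function is concave, and $\phi(0)\geq c_2\e_N$. Since $\max_I|D_N|\leq C\e_N$, we have $\phi(\e_N^{1/2})\geq-C\e_N$. Hence there is a constant $c_3>0$ such that
\begin{equation}\label{e:high}
\phi(h)\geq c_2\e_N/2\qquad\text{for }0\leq h\leq c_3\e_N^{1/2}.
\end{equation}

Suppose that $\phi$ has a corner at some $h\in(0,c_3\e_N^{1/2}]$. Lemma \ref{l:polygon}(a) provides a lattice vector $v'=t'(h,1)$ with $M(v')=g_N(v')$. The vectors $v$ and $v'$ are not parallel, so $Tt'h\geq V$. Thus $t'\geq cN\e_N^{-1/2}$. Lemma \ref{l:simple}, applied in frame $\theta_*$ with $r=c_0N$, now gives
\[
\phi(h)=\frac{M(v')}{t'}-2\leq\frac{CN^{2/3}Y}{t'}\leq CY\,\e_N(\log N)^{-1/3}.
\]
Here $Y$ does not depend on $v'$, and its mean is bounded. By \eqref{e:high}, such a corner requires that $Y\geq c(\log N)^{1/3}$, an event whose probability tends to zero. So $\phi$ is linear on $[0,c_3\e_N^{1/2}]$, and some facet has length at least $c\,\e_N^{1/2}$. This completes the proof of Theorem \ref{t:extreme}. \qed

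\end{document}
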